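# Dense walls in the big cone of a threefold: volumes and Zariski decompositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth complex projective threefold whose volume function is nowhere $C^3$ on a nonempty open subcone of the big cone. This disproves the conjecture that the volume is real analytic on a dense open set, and also Lazarsfeld's conjecture on one-sided smoothness in ample directions. The same threefold carries a big Cartier divisor with no Zariski decomposition on any birational model. In each case three is the smallest possible dimension.

## 1. Introduction

We work over $\mathbb C$.

### Regularity of the volume

The volume function of a smooth projective variety is $C^1$ on the big cone, by Boucksom–Favre–Jonsson [BFJ] and Lazarsfeld–Mustață [LM]. Cao and Tosatti [CT] proved that it is locally $C^{1,1}$ there, and three times differentiable almost everywhere in Alexandrov's sense. On surfaces it is piecewise polynomial for a locally finite decomposition of the big cone [BKS].

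Ein, Lazarsfeld, Mustață, Nakamaye and Popa conjectured that the volume is always real analytic on a "large" open subset of the big cone [ELMNP, Conjecture 2.18]; see also [La, Remark 2.2.52]. They proposed "dense" as the precise meaning, while warning of possible clustering. In [CT, Remark 1.6] the conjecture is stated as the existence of a wall-and-chamber decomposition, with walls allowed to accumulate, such that the volume is smooth on each chamber. Lazarsfeld has also conjectured that for $D$ big and $\omega$ ample, the function $t\mapsto\operatorname{vol}(D-t\omega)$ is smooth on some interval $[0,\varepsilon)$ [CT, Remark 1.5].

The known pathologies leave both conjectures open. Filip–Lesieutre–Tosatti [FLT] found irregular behaviour at the boundary of the big cone. Cao–Tosatti [CT, Theorem 1.4] transferred it to special big classes on a fourfold. The wild volume functions of Küronya–Lozovanu–Maclean [KLM] belong to incomplete linear series.

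**Theorem A.** *There are a smooth projective threefold $Y$ and a nonempty open convex cone $U\subset\operatorname{Big}(Y)$ such that the rational classes at which $\operatorname{vol}_Y$ has no third-order Taylor expansion are dense in $U$. In particular, $\operatorname{vol}_Y$ is not $C^3$ on any nonempty open subset of $U$.*

**Corollary B.** *There are a big class $D$ and an ample class $\omega$ in $N^1(Y)_{\mathbb R}$ such that $t\mapsto\operatorname{vol}(D-t\omega)$ is not $C^4$ on any nonempty open subinterval of $[0,1]$.*

Thus the first conjecture fails under any reading of "large" that implies dense, and the second fails as stated. The products $Y\times\mathbb P^{d-3}$ give counterexamples in every dimension $d\ge3$.

### Zariski decompositions

A big $\mathbb R$-divisor $D$ on $Y$ has a *birational Zariski decomposition* if $\mu^*D-N_\sigma(\mu^*D)$ is nef for some birational morphism $\mu:Y'\to Y$ with $Y'$ smooth and projective. Here $N_\sigma$ is Nakayama's negative part. For big divisors this agrees with the notions of Fujita and of Cutkosky–Kawamata–Moriwaki [Na, III.1].

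Such decompositions always exist on surfaces. Cutkosky [Cu] showed that on threefolds irrational coefficients must be allowed. Nakayama [Na, IV.2.10] found a big divisor on a fourfold with no birational Zariski decomposition. Lesieutre [Le] found a pseudoeffective counterexample on a threefold, but it is irrational and not big. To my knowledge, the case of big divisors on threefolds has remained open, even for $\mathbb R$-divisors.

**Theorem C.** *For the same $Y$ and $U$:*

1. *The classes in $U$ with a birational Zariski decomposition are dense in $U$, but lie in a countable union of proper linear subspaces.*
2. *There is a big Cartier divisor, with class in $U$, that has no birational Zariski decomposition.*

### The idea

The mechanism comes from the work of Brambilla, Dumitrescu, Postinghel and Santana Sánchez [BDPS, §§6–8] on blow-ups of $\mathbb P^n$. There, the orbit of one curve class under a discrete group produces infinitely many walls. Each class in the orbit sweeps out a subvariety. Beyond the corresponding wall, that subvariety enters the base locus with a multiplicity $k$ read off from the intersection number. On a threefold, a base curve contributes $\binom{k+1}{3}$ to their expected dimension, so its wall should make the third derivative of the volume jump.

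We prove a general form of this jump in §2. We then arrange for the places where it occurs to be dense, by replacing a Weyl group orbit with the simple closed geodesics on a hyperbolic surface. These form finitely many orbits of the mapping class group.

The link with algebraic geometry is a Tsuchihashi cusp [Ts]. Its divisor classes correspond to equivariant functions on a Lorentzian cone. The relation between such functions and geodesic laminations is due to Mess [Me]; see also [BF]. No theorem of [BDPS] is needed in the proofs.

## 2. A cubic wall-crossing inequality

We use the following facts on smooth projective threefolds.

**(V1)** The volume is continuous, is invariant under birational pullback, and equals $D^3$ for nef $D$. It does not decrease under birational pushforward or on adding an effective divisor. Its cube root is concave on the big cone [La, §§2.2.C, 11.4].

**(V2)** The volume is $C^1$ on the big cone, with derivative $3\langle D^2\rangle\cdot Q$ at $D$ in the direction $Q$ [BFJ]. If $D$ is nef and big, then $\langle D^2\rangle=D^2$. If $D$ is a big $\mathbb Q$-divisor and $Q$ is nef, then
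$$\langle D^2\rangle\cdot Q=\sup_m R_m^2\cdot\nu_m^*Q .$$
Here $m$ is sufficiently divisible, $\nu_m$ resolves the base ideal of $|mD|$, and $mR_m$ is the moving part.

**(V3)** Let $D$ be big and $N$ effective. Then $\operatorname{vol}(D-N)=\operatorname{vol}(D)$ if and only if $N\le N_\sigma(D)$ [FKL, Theorem A]. If $D-N$ is nef, then $N_\sigma(D)\le N$ [Na, III.1].

**Proposition 2.1.** *Let $Z$ be a smooth projective threefold and $E=\bigcup E_i$ a reduced divisor. Suppose that $F=\sum f_iE_i$ has all $f_i>0$ and that each $-F|_{E_i}$ is ample. Let $P,Q$ be nef $\mathbb Q$-divisors such that:*

- *(a) $P$ is the sum of an ample class and an effective divisor supported on $E$;*
- *(b) $P^2\cdot E_i=P\cdot Q\cdot E_i=Q^2\cdot E_i=0$ for all $i$;*
- *(c) $P|_{E_1}\equiv0$ and $Q|_{E_1}\not\equiv0$.*

*Then there is $\kappa>0$ such that, for all small $t>0$,*
$$\operatorname{vol}(P-tQ)\ge(P-tQ)^3+\kappa t^3 .$$

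*Proof.* Consider the curve class $\beta=-F\cdot E_1$. It is ample on $E_1$, so curves in a multiple of $\beta$ sweep out $E_1$. Hence $\beta$ is nonnegative on every prime divisor other than $E_1$. By (c), $P\cdot\beta=0$ and $Q\cdot\beta>0$.

Let $t>0$ be small and rational, and put $D=P-tQ$. By (a), $D$ is big and the base locus of $|mD|$ lies in $E$ for sufficiently divisible $m$. Resolve the base ideal by $\nu:Z'\to Z$, an isomorphism outside $E$. Write $\nu^*D=R+G$, where $mR$ is the moving part, and write $\nu_*G=\sum n_iE_i$.

A general member of the moving part does not contain the strict transform of $E_1$. Therefore
$$0\le\nu_*R\cdot\beta\le-t\,Q\cdot\beta-n_1E_1\cdot\beta .$$
It follows that $E_1\cdot\beta<0$ and
$$n_1\ge t\,\frac{Q\cdot\beta}{|E_1\cdot\beta|}. \tag{2.1}$$

Write $\nu^*F=\sum F_j$, where the $F_j$ are positive multiples of distinct prime divisors and $F_1$ is supported on the strict transform of $E_1$. Then $G=\sum x_jF_j$ with $x_1=n_1/f_1$. For the symmetric form $q(B,B')=\nu^*Q\cdot B\cdot B'$ we have the identity familiar from Zariski's lemma:
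$$q(G,G)=\sum_jx_j^2\,q(F_j,\nu^*F)-\sum_{j<k}(x_j-x_k)^2q(F_j,F_k).$$
Since $Q$ is nef, $q(F_j,F_k)\ge0$ for $j\ne k$, and $q(F_j,\nu^*F)=Q\cdot F\cdot\nu_*F_j\le0$. Keeping only the term $j=1$ of the first sum and using (2.1), we get
$$q(G,G)\le-\frac{n_1^2}{f_1}\,Q\cdot\beta\le-\kappa t^2,\qquad \kappa=\frac{(Q\cdot\beta)^3}{f_1(E_1\cdot\beta)^2}.$$

By (b), $D\cdot Q\cdot\nu_*G=0$. Hence
$$R^2\cdot\nu^*Q=D^2\cdot Q+q(G,G)\le D^2\cdot Q-\kappa t^2 .$$
This bound is independent of $m$, so (V2) gives
$$\frac{d}{dt}\Big(\operatorname{vol}(P-tQ)-(P-tQ)^3\Big)\ge3\kappa t^2 .$$
By continuity this also holds for small irrational $t>0$. Integrate from $0$. ∎

## 3. Convex functions over a hyperbolic surface

### 3.1. The surface

Put $\lambda=(3+\sqrt5)/2$, and let a prime denote conjugation in $\mathbb Q(\sqrt5)$. Set
$$\mathcal O=\left\{\begin{pmatrix}p&q\\2q'&p'\end{pmatrix}:p,q\in\mathbb Z[\lambda]\right\},\qquad
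a=\begin{pmatrix}\lambda&0\\0&\lambda'\end{pmatrix},\qquad
b=\begin{pmatrix}3\lambda'&2\\4&3\lambda\end{pmatrix}.$$
The prime $2$ is inert in $\mathbb Q(\sqrt5)$, so it is not a norm. Thus $\mathcal O$ is an order in an indefinite quaternion division algebra over $\mathbb Q$. Its determinant-one group $\mathcal O^1$ is therefore discrete and cocompact in $\mathrm{SL}_2(\mathbb R)$ [MR, Ch. 8]. We have $a,b\in\mathcal O^1$ and
$$\operatorname{tr}a=3,\qquad\operatorname{tr}b=9,\qquad\operatorname{tr}ab=6,\qquad\operatorname{tr}(aba^{-1}b^{-1})=-38. \tag{3.1}$$

By the classical description of one-holed tori [Go, §4], (3.1) implies the following.

- The group $\Pi=\langle a,b\rangle$ is free and acts faithfully on the hyperbolic plane $\mathbb H$. The convex core $T$ of $\mathbb H/\Pi$ is a one-holed torus with geodesic boundary.
- The simple closed geodesics in the interior of $T$ are the geodesics $c_\gamma$ represented by elements $\gamma$ that belong to a basis of $\Pi$.
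- For a basis $(\eta,\gamma)$, the axes of $\eta$ and $\gamma$ cross, and $c_\eta$ meets $c_\gamma$ exactly once.

Modulo $3\mathcal O$ we have $a^2\equiv b^2\equiv(ab)^2\equiv-1$. So the residues of $\pm1,\pm a,\pm b,\pm ab$ form a group. Its preimage $\Gamma_1\subset\mathcal O^1$ has finite index and contains $\Pi$.

The group $\Gamma_1$ has no elliptic elements. Indeed, if $\det(1+3u)=1$ with $u\in\mathcal O$, then $\operatorname{tr}(1+3u)=2-9\det u$. So every trace in $\Gamma_1$ is divisible by $3$ or congruent to $\pm2$ modulo $9$, which excludes traces $\pm1$. An element of trace $0$ would have $p\in\mathbb Z\sqrt5$. Reducing its determinant modulo $\sqrt5$ would give $q^2=2$ in $\mathbb F_5$, which is impossible.

Thus $\mathbb H/\Gamma_1$ is a closed hyperbolic surface. By Scott's theorem [Sc], a compact subset of the cover associated with a finitely generated subgroup embeds in an intermediate finite cover. We may therefore fix a finite-index subgroup $\Gamma\subset\Gamma_1/\{\pm1\}$ containing $\Pi$ such that $T$ embeds in
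$$S=\mathbb H/\Gamma .$$
Let $g\ge2$ be the genus of $S$. The torus $T$ is needed only for Theorem C(2).

### 3.2. Fans and automorphic functions

The group $\Gamma$ acts by conjugation on $V=\mathfrak{sl}_2(\mathbb R)$ and preserves the lattice $L=\mathcal O\cap V$. Let $M\subset V^*$ be the dual lattice. The form $\det$ has signature $(1,2)$. Let $\mathcal C$ be a component of $\{\det>0\}$, so that $\mathcal C/\mathbb R_{>0}=\mathbb H$. We identify subsets of $\mathbb H$ with the cones over them. Geodesics are then plane sections of $\mathcal C$.

An *admissible fan* is a $\Gamma$-invariant rational polyhedral fan with support $\mathcal C\cup\{0\}$ and finitely many orbits of cones. We identify rays with their primitive generators. A function on $\mathcal C$ is *PL* if it is linear on the cones of some admissible fan. Real coefficients are allowed.

An admissible fan is *good* if it is regular and there is a positive invariant rational PL function $h$ that is strictly concave with respect to it.

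**Lemma 3.1.** *Admissible fans exist, and each has a good refinement.*

*Proof.* Put $\langle u,v\rangle=-\frac12\operatorname{tr}(uv)$. For $u,v\in\mathcal C$ this equals $\sqrt{\det u\det v}\,\cosh d(u,v)$. For rational $u_1,u_2\in\mathcal C$ of equal determinant, the function
$$v\longmapsto\min_{\gamma\in\Gamma,\ i=1,2}\langle\gamma u_i,v\rangle$$
is positive, invariant and concave. Its domains of linearity are compact Voronoi cells in $\mathbb H$, and they form an admissible fan.

Let $p$ be a point on a two-dimensional cone $\sigma$ of a given admissible fan. Take $u_1\ne u_2$ close to $p$ and symmetric about the plane of $\sigma$. The function then bends along $\sigma$ near $p$. By cocompactness, a finite sum $h$ of such functions bends along all two-dimensional cones of the fan. Its domains of linearity therefore refine the fan.

Now take an invariant barycentric subdivision, so that no cone has two $\Gamma$-equivalent rays. Desingularize by the usual star subdivisions, one orbit at a time. At each step, strict concavity is restored by slightly increasing $h$ on the new rays. ∎

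Write $\gamma\varphi=\varphi\circ\gamma^{-1}$. A PL function $\varphi$ is *automorphic* if $\gamma\varphi-\varphi$ is linear for every $\gamma\in\Gamma$. These differences form a cocycle, whose class we denote by
$$[\varphi]\in\mathcal H:=H^1(\Gamma,V^*)=H^1(\Gamma,M)\otimes\mathbb R,\qquad \dim\mathcal H=6g-6 .$$
Two automorphic functions have the same class exactly when their difference is the sum of an invariant function and a linear form.

### 3.3. Multicurves

Let $c$ be a simple closed geodesic on $S$. Each lift $\tilde c\subset\mathbb H$ is the axis of a generator $\eta$ of its stabilizer. It is cut out by the integral linear form
$$\ell_{\tilde c}(v)=\pm\operatorname{tr}\big((\eta-\eta^{-1})v\big).$$
Choose a base point $o$ off the lifts, choose the signs so that $\ell_{\tilde c}(o)<0$, and put
$$\varphi_c=\sum_{\tilde c}\max(\ell_{\tilde c},0).$$
This locally finite sum is a convex rational PL function, bent exactly along the lifts of $c$. Changing $o$ changes it by a linear form. It is automorphic, with
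$$\gamma\varphi_c-\varphi_c=-\sum_{\tilde c\text{ separating }o\text{ from }\gamma o}\ell_{\tilde c}. \tag{3.2}$$

A *multicurve* is a possibly empty union of disjoint simple closed geodesics $c_i$. A *multicurve function* is a sum $\sum w_i\varphi_{c_i}$ with all $w_i>0$, plus a linear form. Its class in $\mathcal H$ is a *multicurve class*.

**Proposition 3.2** (Thurston, Kerckhoff). *The classes $w[\varphi_c]$, with $c$ a simple closed geodesic and $w\in\mathbb Q_{>0}$, are dense in $\mathcal H$.*

*Proof.* The trace form identifies $\mathcal H$ with $H^1(\Gamma,\mathfrak{sl}_2(\mathbb R))$, the tangent space to Teichmüller space at $S$. It identifies $\ell_{\tilde c}$ with an infinitesimal translation along $\tilde c$ whose speed depends only on $c$. By our sign rule, these translations are all to the left, or all to the right, as seen from $o$. So, up to a sign independent of $c$, (3.2) is a positive multiple of the infinitesimal left twist along $c$.

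The infinitesimal left earthquake map, from measured laminations to this tangent space, is continuous, positively homogeneous and surjective ([Ke83]; [Ke85, Proposition 2.6]). Weighted simple closed curves are dense among measured laminations [FLP]. ∎

**Lemma 3.3** (maximum principle). *Let $\Omega$ be all of $\mathcal C$, a geodesic, or the closure of a component of the complement of the lifts of a multicurve. If an invariant PL function $u$ is convex on $\Omega$, then $u\le0$ on $\Omega$.*

*Proof.* By cocompactness, $|u|\le K\sqrt{\det}$ for some $K$. On an affine disc section of $\mathcal C$, the function $u$ therefore extends continuously by zero to the boundary circle. If $u$ is convex on a full chord, it is nonpositive there. This proves the first two cases. In the third, each point of $\Omega$ lies on a segment in $\Omega$ whose endpoints are on the circle or on boundary geodesics of $\Omega$. At such endpoints $u\le 0$. ∎

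## 4. The threefold

### 4.1. The cusp

We recall Tsuchihashi's construction ([Ts, §1]; [Od, §4.2]). Let $\mathbb T=L\otimes\mathbb C^*$, with the map $-\log|\cdot|:\mathbb T\to V$. A good fan $\Delta$ defines a smooth toric variety, locally of finite type. Let $\widetilde W_\Delta$ be the open subset consisting of the toric boundary and the preimage of $\mathcal C$.

The group $\Gamma$ acts freely and properly discontinuously on $\widetilde W_\Delta$. In the quotient $W_\Delta$, the boundary becomes a compact divisor $E$. It contracts to a normal isolated singularity $(W,x)$, independent of $\Delta$.

A ray $v$ gives a smooth complete toric surface $\widetilde E_v$, which is the normalization of a component $E_v$ of $E$. A two-dimensional cone $\sigma$ gives a toric curve $\widetilde C_\sigma$, with image $C_\sigma\subset E$. For a function $\varphi$ linear on the cones of $\Delta$, put $\widetilde D_\varphi=\sum_v\varphi(v)\widetilde E_v$. We call $\widetilde D_\varphi\cdot\widetilde C_\sigma$ the *bend* of $\varphi$ along $\sigma$. The function is convex exactly when all its bends are nonnegative.

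If $\varphi$ is invariant, then $\widetilde D_\varphi$ descends to an $\mathbb R$-divisor $E(\varphi)$ supported on $E$. Every $\mathbb R$-divisor supported on $E$ has this form.

### 4.2. Algebraization

Fix a good fan $\Delta$, and cocycles $t_1,\dots,t_{6g-6}:\Gamma\to M$ whose classes span $\mathcal H$. The group acts freely on the rays of $\Delta$. For representatives $v$ of the orbits, set $\varphi_j(\gamma^{-1}v)=t_j(\gamma)(v)$, and extend linearly on cones. The cocycle identity gives $\gamma\varphi_j-\varphi_j=t_j(\gamma)$.

The maps $f\mapsto\chi^{t_j(\gamma)}\cdot(f\circ\gamma^{-1})$ define a $\Gamma$-linearization of the line bundle of $\widetilde D_{\varphi_j}$. It descends to a line bundle $\mathcal L_j$ on $W_\Delta$. The direct image $\mathcal G_j$ of $\mathcal L_j$ on $W$ is coherent, and it is invertible away from $x$.

We use two algebraization theorems.

- A normal isolated analytic singularity is isomorphic to the germ of an algebraic variety ([Ar69, Theorem 3.8], together with [Ar68]).
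- Let $R$ be a Noetherian henselian local ring. A finite $\widehat R$-module that is locally free on the punctured spectrum is the completion of a finite $R$-module [El, Théorème 3].

Apply the first to $(W,x)$. Apply the second to the henselization of the resulting algebraic local ring and to the completed stalks of the $\mathcal G_j$. After passing to an étale neighbourhood, we obtain algebraic coherent sheaves $\mathcal F_j$ with these completed stalks. Finite modules over a Noetherian local ring are isomorphic if their completions are. Hence $\mathcal F_j^{\rm an}\cong\mathcal G_j$ near $x$.

Shrink, compactify, resolve the singularities other than $x$, and extend the sheaves. We obtain a normal projective threefold $X$, smooth away from $x$, with $(X^{\rm an},x)\cong(W,x)$. It carries coherent sheaves $\mathcal F_j$ of rank one that agree with the $\mathcal G_j$ near $x$.

For any good fan $\Delta'$, glue $X\setminus\{x\}$ to a neighbourhood of the boundary in $W_{\Delta'}$. This gives a compact complex manifold with a modification $\pi:Y_{\Delta'}\to X$. On each such model we write $E$ for the exceptional divisor and $A$ for the pullback of a fixed ample divisor on $X$.

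Let $h$ be the strictly concave function of $\Delta'$, scaled to be integral, and put $F=E(h)$. By the toric ampleness criterion, $-F$ is ample on every $\widetilde E_v$, and hence on $E$. So $-F$ is $\pi$-ample, and $kA-F$ is ample for $k\gg0$. Thus every $Y_{\Delta'}$ is a smooth projective threefold. We set
$$Y=Y_\Delta .$$

### 4.3. Numerical classes

**Lemma 4.1.** *For $D\in N^1(Y_{\Delta'})_{\mathbb R}$ there is a function $\varphi_D$, linear on the cones of $\Delta'$, whose bend along each $\sigma$ is $D\cdot C_\sigma$. It is automorphic, and unique up to a linear form. The linear map*
$$\tau:N^1(Y)_{\mathbb R}\to\mathcal H,\qquad\tau(D)=[\varphi_D],$$
*is defined over $\mathbb Q$ and is surjective.*

*Proof.* The pullback of $D$ to $\widetilde E_v$ is the class of a toric $\mathbb R$-divisor. This gives a function with the prescribed bends on the open star of $v$. Such local functions are unique up to linear forms. They glue because $\mathbb H$ is simply connected. The bends are $\Gamma$-invariant, so the resulting function is automorphic. The construction is linear and preserves rationality.

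The double dual $\mathcal L_j'=(\pi^*\mathcal F_j)^{\vee\vee}$ is a line bundle on the smooth variety $Y$. Near $E$, the natural map $\pi^*\mathcal G_j\to\mathcal L_j$ induces a map $\mathcal L_j'\to\mathcal L_j$ that is an isomorphism off $E$. So the two bundles differ there by a divisor supported on $E$. Such a divisor corresponds to an invariant function, and therefore $\tau(\mathcal L_j')=[t_j]$. ∎

The usual toric dictionary gives the following facts.

**(T1)** If $\Delta'$ refines $\Delta$, there is a birational morphism $\mu:Y_{\Delta'}\to Y$. It satisfies $\varphi_{\mu^*D}=\varphi_D$ and $\mu^*E(u)=E(u)$. Also $\varphi_{E(u)}=u$.

**(T2)** The class $D$ is nef on $E$ if and only if $\varphi_D$ is convex.

**(T3)** Suppose $\varphi_D$ is convex. The polygon of $D|_{\widetilde E_v}$ is then the set of linear forms supporting $\varphi_D$ at $v$, and $D^2\cdot E_v$ is twice its area. Hence $D|_{E_v}\equiv0$ exactly when $\varphi_D$ is linear near $v$. Likewise $D^2\cdot E_v=0$ exactly when $\varphi_D$ is, near $v$, the maximum of at most two linear forms.

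### 4.4. The cone $U$

Let $U\subset N^1(Y)_{\mathbb R}$ be the set of classes $D$ such that:

1. $D\cdot C_\sigma<0$ for every two-dimensional cone $\sigma\in\Delta$;
2. $D=H+E(r)$ for some ample class $H$ and some effective divisor $E(r)$ supported on $E$.

This is an open convex cone of big classes. It contains $kA+F=(kA-F)+2F$ for $k\gg0$. So $\tau(U)$ is an open cone containing $0$, and therefore
$$\tau(U)=\mathcal H .$$
Since $\tau$ is rational and $U$ is open, every rational class in $\mathcal H$ is the image of a rational class in $U$.

Let $D=H+E(r)\in U$, and let $\psi$ be an automorphic PL function with $[\psi]=\tau(D)$. Add a linear form to $\varphi_D$ so that $n=\varphi_D-\psi$ is invariant. On any good refinement $\Delta'$ of $\Delta$ on whose cones $\psi$ is linear, define
$$D_\psi=\mu^*D-E(n)=\mu^*H+E(r-n). \tag{4.1}$$
The function associated with $D_\psi$ is $\psi$.

**Lemma 4.2.** *If $\psi$ is convex, then $n>0$ everywhere. If $\psi$ is a multicurve function, then also $n\le r$, the class $D_\psi$ is nef and big, and*
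$$\operatorname{vol}(D)=D_\psi^3 .$$

*Proof.* Let $h$ be the strictly concave function of $\Delta$. The bends of $\varphi_D$ on $\Delta$ are negative and take finitely many values. So $\varepsilon h-\varphi_D$ is convex for small $\varepsilon>0$. If $\psi$ is convex, then $\varepsilon h-n$ is convex and invariant. Lemma 3.3 gives $n\ge\varepsilon h>0$.

Now let $\psi$ be a multicurve function. The function $\varphi_H=\varphi_D-r$ is convex. Hence the invariant function $n-r=\varphi_H-\psi$ is convex on the closure of each complementary region of the lifted multicurve. Lemma 3.3 gives $n\le r$.

By (4.1), $D_\psi$ is big and is nonnegative on curves not contained in $E$. It is nef on $E$ by (T2), so it is nef.

By (T3), $D_\psi^2\cdot E(n)=0$. The function $s\mapsto\operatorname{vol}(D_\psi+sE(n))^{1/3}$ is concave and nondecreasing for $s\ge0$. By (V2) its derivative at $0$ vanishes, so it is constant. Take $s=1$. ∎

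## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Let $U'\subset U$ be nonempty and open. Then $\tau(U')$ is open. By Proposition 3.2, there is a rational class $D\in U'$ with $\tau(D)=w[\varphi_c]$, where $c$ is a simple closed geodesic and $w\in\mathbb Q_{>0}$.

Since $g\ge2$, there is a simple closed geodesic $c'$ disjoint from $c$. Choose a rational class $D'\in U$ with $\tau(D')=[\varphi_{c'}]$. Let $\Delta'$ be a good refinement of $\Delta$ on whose cones both $\varphi_c$ and $\varphi_{c'}$ are linear. On $Z=Y_{\Delta'}$ put
$$P=D_{w\varphi_c},\qquad Q=D'_{\varphi_{c'}} .$$
By Lemma 4.2 these are nef rational classes, and
$$\mu^*(D+tD')=P+tQ+E(n+tn')\qquad\text{with } n,n'>0. \tag{5.1}$$

For $t\ge0$ the class $D+tD'$ lies in $U$, and $w\varphi_c+t\varphi_{c'}$ is a multicurve function. Lemma 4.2 gives
$$\operatorname{vol}(D+tD')=(P+tQ)^3\qquad(t\ge0). \tag{5.2}$$

We check the hypotheses of Proposition 2.1 on $Z$, using the divisor $F$ that §4.2 attaches to $\Delta'$.

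- (a) For small $\delta>0$, the class $\mu^*H-\delta F=(\mu^*H-\delta kA)+\delta(kA-F)$ is ample. By (4.1) and Lemma 4.2, $P$ is the sum of this class and an effective divisor supported on $E$.
- (b) The lifts of $c$ and $c'$ are pairwise disjoint. By (T3), on each $E_v$ one of $P,Q$ is numerically trivial and the other has square zero.
- (c) Take $E_1=E_v$ for a ray $v$ lying on a lift of $c'$.

For small $t<0$ we still have $n+tn'\ge0$. So (5.1) and Proposition 2.1 give
$$\operatorname{vol}(D+tD')\ge\operatorname{vol}(P+tQ)\ge(P+tQ)^3+\kappa|t|^3. \tag{5.3}$$

By (5.2), a third-order Taylor polynomial of $t\mapsto\operatorname{vol}(D+tD')$ at $0$ would have to be $(P+tQ)^3$. This contradicts (5.3). ∎

*Proof of Corollary B.* For $\omega\in N^1(Y)_{\mathbb R}$ write $\delta_\omega f(B)=f(B+\omega)-f(B)$. Let $I$ be a compact interval with distinct rational endpoints, and let $K\in\mathbb N$. Define $\mathcal Z_{I,K}$ to be the set of pairs $(D,\omega)$ such that $D+I\omega\subset U$ and
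$$|\delta_{s\omega}^4\operatorname{vol}(D+t\omega)|\le Ks^4\qquad\text{whenever }t,\ t+4s\in I .$$
This set is relatively closed in the open set of pairs with $D+I\omega\subset U$.

Suppose it has an interior point $(D_0,\omega_0)$. Let $t_0$ be the midpoint of $I$. For $B$ near $B_0=D_0+t_0\omega_0$ and $\omega$ near $\omega_0$, the pair $(B-t_0\omega,\omega)$ lies in $\mathcal Z_{I,K}$. Letting $s\to0$ shows that the distribution $\partial_\omega^4\operatorname{vol}$ is bounded near $B_0$.

Choose a basis $\omega_1,\dots,\omega_\rho$ of $N^1(Y)_{\mathbb R}$ among these $\omega$. The operator $\sum_i\partial_{\omega_i}^4$ is elliptic. Interior $L^p$ regularity gives $\operatorname{vol}\in W^{4,p}$ near $B_0$ for every $1<p<\infty$. By Sobolev embedding, the volume is $C^3$ near $B_0\in U$. This contradicts Theorem A.

So each $\mathcal Z_{I,K}$ is nowhere dense. The pairs with $\omega$ ample and $D+[-1,0]\omega\subset U$ form a nonempty open set. By Baire's theorem, one of them lies in no $\mathcal Z_{I,K}$. For this pair, $t\mapsto\operatorname{vol}(D-t\omega)$ is not $C^4$ on any nonempty open subinterval of $[0,1]$. ∎

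## 6. A criterion for Zariski decomposition

**Theorem 6.1.** *A class $D\in U$ has a birational Zariski decomposition if and only if $\tau(D)$ is a multicurve class.*

*Proof.* Suppose $\tau(D)=[\psi]$ for a multicurve function $\psi$. By Lemma 4.2 and (V3), $N_\sigma(\mu^*D)=E(n)$, and the positive part $D_\psi$ is nef.

Conversely, let $f:Y'\to Y$ be a smooth projective birational model with $f^*D=P'+N'$, where $N'=N_\sigma(f^*D)$ and $P'$ is nef. Write $D=H+E(r)$. By (V3),
$$0\le N'\le f^*E(r),\qquad\operatorname{vol}(P')=\operatorname{vol}(D).$$
Each primitive $v\in\mathcal C\cap L$ is a ray of some good refinement of $\Delta$. It therefore defines a divisorial valuation $\operatorname{ord}_v$. Put $n(v)=\operatorname{ord}_v(N')$. Then $0\le n(v)\le r(v)$.

*Step 1: $n$ extends to an invariant PL function.* Invariance is clear, since $\operatorname{ord}_{\gamma v}=\operatorname{ord}_v$.

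Let $\mathfrak a$ be a nonzero ideal sheaf on $Y$, and let $\sigma$ be a maximal cone of $\Delta$. Expand local generators of $\mathfrak a$ in the toric coordinates at the point of $Y$ corresponding to $\sigma$. For $v\in\sigma$, the number $\operatorname{ord}_v(\mathfrak a)$ is the minimum of $m(v)$ over the exponents $m\in\mathbb N^3$ that occur. Only the finitely many minimal exponents matter. Thus $v\mapsto\operatorname{ord}_v(\mathfrak a)$ is PL.

The morphism $f$ is the blow-up of an ideal $\mathfrak b$. Write $\mathfrak b\mathcal O_{Y'}=\mathcal O_{Y'}(-B)$, so that $-B$ is $f$-ample. Let $N_i$ be a prime divisor on $Y'$. For $k\gg0$ the sheaf $\mathcal O_{Y'}(-N_i-kB)$ is $f$-generated, so it equals $\mathfrak a\mathcal O_{Y'}$ for an ideal $\mathfrak a$ on $Y$. Hence
$$\operatorname{ord}_v(N_i)=\operatorname{ord}_v(\mathfrak a)-k\operatorname{ord}_v(\mathfrak b)$$
is PL in $v$, and so is $n$.

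Put $\psi=\varphi_D-n$. Let $\Delta'$ be any good refinement of $\Delta$ on whose cones $\psi$ is linear. Take a common resolution $p:Y''\to Y'$, $q:Y''\to Y_{\Delta'}$. Since $N'$ lies over $x$, we have $q_*p^*N'=E(n)$, and therefore
$$D_\psi=q_*p^*P'. \tag{6.1}$$

*Step 2: $\psi$ is convex.* For an ample class $H'$ on $Y_{\Delta'}$ and a ray $v$ of $\Delta'$, (6.1) gives
$$D_\psi\cdot H'\cdot E_v=p^*P'\cdot q^*H'\cdot q^*E_v\ge0 .$$
Suppose $\psi$ has a negative bend along a two-dimensional cone. Refine $\Delta'$ so that it has a ray $v$ in the relative interior of that cone. Near $v$, the function $-\psi$ is the maximum of two distinct linear forms. So $-D_\psi|_{\widetilde E_v}$ is nef and nonzero. This gives $D_\psi\cdot H'\cdot E_v<0$, a contradiction.

*Step 3: $\psi$ is a multicurve function.* Since $n\le r$ and $\psi$ is convex, (4.1) and (T2) show that $D_\psi$ is nef and big. By (6.1),
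$$\operatorname{vol}(D_\psi)\ge\operatorname{vol}(P')=\operatorname{vol}(D).$$
By Lemma 4.2, $n(v)>0$ for every ray $v$. The function $s\mapsto\operatorname{vol}(D_\psi+sE_v)$ is therefore constant on the nontrivial interval $[0,n(v)]$. By (V2), $D_\psi^2\cdot E_v=0$.

By (T3), $\psi$ is the maximum of at most two linear forms near each ray. Away from the rays this is automatic. So its bending locus is an invariant, locally finite union of disjoint complete geodesics. In other words, it is the preimage of a multicurve $\bigcup c_i$.

Near a lift $\tilde c$, the function $\psi$ is a linear form plus $w\max(\ell_{\tilde c},0)$ with $w>0$. The number $w$ is constant along $\tilde c$. Since $\psi$ is automorphic, $w$ takes the same value $w_i$ on all lifts of $c_i$. Thus $\psi-\sum w_i\varphi_{c_i}$ is linear. ∎

*Proof of Theorem C(1).* Density follows from Theorem 6.1, Proposition 3.2 and the openness of $\tau$. There are countably many multicurves, each with at most $3g-3$ components. Since $\dim\mathcal H=6g-6$, the multicurve classes lie in a countable union of proper subspaces. So do their preimages under the surjection $\tau$. ∎

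## 7. A Cartier divisor with no Zariski decomposition

The dimension count above says nothing about rational classes. For these we use a congruence on the torus $T\subset S$.

**Proposition 7.1.** *Let $\varphi=\varphi_{c_a}+\varphi_{c_b}$. The rational class $[\varphi]$ is not a multicurve class.*

*Proof.* For an automorphic function $\theta$ and $\gamma\in\Pi$, define
$$\alpha_\theta(\gamma)=\tfrac12(\gamma\theta-\theta)(\gamma-\gamma^{-1}).$$
Up to normalization, this is the Margulis invariant. It depends only on $[\theta]$, because $\gamma$ fixes the vector $\gamma-\gamma^{-1}\in V$.

Apply (3.2) with $o$ on the axis of $\gamma$, or very close to it if that axis is a lift of $c$. We obtain two facts.

- (i) If $c$ does not cross the closed geodesic of $\gamma$ transversally, then $\alpha_{\varphi_c}(\gamma)=0$.
- (ii) If $(\eta,\gamma)$ is a basis of $\Pi$ and $c=c_\eta$, then exactly one lift contributes. We may take it to be the axis of $\eta$, so
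$$\alpha_{\varphi_c}(\gamma)=\pm\operatorname{tr}\big((\eta-\eta^{-1})\gamma\big)=\pm\big(2\operatorname{tr}(\eta\gamma)-\operatorname{tr}\eta\operatorname{tr}\gamma\big).$$

*Step 1: $\alpha_\varphi(\gamma)\ne0$ whenever $\gamma$ belongs to a basis of $\Pi$.*

By (3.1), $\operatorname{tr}(a^2b)=9$ and $\operatorname{tr}(ab^2)=51$. For the bases $(a,b)$, $(a,ab)$ and $(b,ab)$, the last bracket in (ii) equals $-15$, $0$ and $48$ respectively. Hence
$$\alpha_\varphi(a)=\pm15,\qquad\alpha_\varphi(b)=\pm15,\qquad\alpha_\varphi(ab)=\pm48. \tag{7.1}$$

Write $(\gamma\varphi-\varphi)(v)=\operatorname{tr}(t(\gamma)v)$ with $t(\gamma)\in V$. By the cocycle identity, $\gamma\mapsto(1+\epsilon\,t(\gamma))\gamma$ is a homomorphism $\Pi\to\mathrm{SL}_2(\mathbb R[\epsilon]/(\epsilon^2))$. Its trace is
$$\Theta(\gamma)=\operatorname{tr}\gamma+\epsilon\,\alpha_\varphi(\gamma).$$
As over any commutative ring, we have $\Theta(\gamma^{-1})=\Theta(\gamma)$ and
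$$\Theta(\eta\gamma)+\Theta(\eta\gamma^{-1})=\Theta(\eta)\Theta(\gamma). \tag{7.2}$$

Let
$$\mathcal S=\{3k+3l\epsilon: k,l\in\mathbb Z,\ 3\nmid l\}.$$
Call a basis $(\eta,\gamma)$ *special* if $\Theta(\eta)$, $\Theta(\gamma)$ and $\Theta(\eta\gamma)$ all lie in $\mathcal S$. By (3.1) and (7.1), the basis $(a,b)$ is special.

A product of two elements of $\mathcal S$ lies in $9\mathbb Z[\epsilon]$. So for a special basis, (7.2) gives $\Theta(\eta\gamma^{-1})\in\mathcal S$. It follows that the bases
$$(\gamma,\eta),\qquad(\eta,\gamma^{-1}),\qquad(\eta\gamma,\gamma^{-1})$$
are special too. By Nielsen's theorem, these moves generate all changes of basis. Thus every basis is special, which proves Step 1.

*Step 2: the contradiction.* Suppose $[\varphi]=[\psi]$, where $\psi$ is a multicurve function with multicurve $\Lambda$. Add a linear form to $\psi$ so that $u=\psi-\varphi$ is invariant.

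The function $-u$ is convex on the closure of each complementary region of the lifts of $\Lambda$. By Lemma 3.3, $u\ge0$ everywhere. On a lift of $\partial T$, the function $\varphi$ is linear, so $u$ is convex and $u\le0$. Therefore $\psi=\varphi$ on each lift of $\partial T$, and $\psi$ is linear there. This means that $\Lambda$ does not cross $\partial T$ transversally.

Each component of $\Lambda$ thus lies in the interior of $T$ or is disjoint from that interior. If some component lies in the interior, write it as $c_\gamma$ with $\gamma$ in a basis of $\Pi$. Otherwise take $\gamma=a$. In both cases $\Lambda$ does not cross $c_\gamma$ transversally. By (i), $\alpha_\varphi(\gamma)=\alpha_\psi(\gamma)=0$, contradicting Step 1. ∎

*Proof of Theorem C(2).* By §4.4 there is a rational class $D\in U$ with $\tau(D)=[\varphi]$. A positive multiple of $D$ is the class of a big Cartier divisor on $Y$. By Proposition 7.1 and Theorem 6.1, this divisor has no birational Zariski decomposition. ∎
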